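\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage{enumitem, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sHom}{\mathscr H\!om}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\length}{length}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\sO}{\mathscr O}
\newcommand{\sI}{\mathscr I}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
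\newcommand{\sQ}{\mathscr Q}
\newcommand{\sT}{\mathscr T}
\newcommand{\DB}{\underline\Omega}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Lotimes}{\otimes^{L}}
\newcommand{\ol}{\overline}

\begin{document}

\title{Differential forms of finite projective dimension on Du~Bois spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove a homological strengthening of the Lipman--Zariski conjecture for
  potentially Du~Bois varieties, and in particular for rational and for log canonical
  singularities: the sheaf of reflexive $1$-forms has finite projective dimension if
  and only if the variety is a local complete intersection that is smooth in
  codimension two.

  For an arbitrary complex variety $X$ and $m \ge 1$, we show that the Du~Bois
  complexes $\DB^1_X, \dots, \DB^m_X$ are perfect if and only if $X$ is a local
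  complete intersection with $m$-Du~Bois singularities. Consequently, $X$ is smooth
  as soon as the lower half of its Du~Bois complexes are perfect.
\end{abstract}

\maketitle

\section{Introduction}

The K\"ahler differentials of a complex variety $X$ are defined by means of its
equations, and they reflect those equations closely. The variety is smooth exactly when
$\Omega^1_X$ is locally free, and it is a local complete intersection exactly when
$\Omega^1_X$ has projective dimension at most one \cite{Fer67, Vas68}. Birational
geometry and Hodge theory mostly use two substitutes for this sheaf, its double dual
and the first Du~Bois complex:
\begin{equation}\label{eq:maps}
  \Omega^{[1]}_X \longleftarrow \Omega^1_X \longrightarrow \DB^1_X .
\end{equation}
On a normal variety the former is determined by the smooth locus, and the latter is
always assembled from smooth varieties mapping to $X$. It is therefore far from clear
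how much either of them remembers about the equations of $X$.

The oldest instance of this problem is the Lipman--Zariski conjecture. It predicts that
$X$ is smooth if $\Omega^{[1]}_X$, or equivalently the tangent sheaf $\sT_X$, is locally
free \cite{Lip65}. It holds if $X$ is smooth in codimension two \cite{Fle88}, a local
complete intersection \cite{SS72, Kal11}, klt \cite{GKKP11}, or log canonical
\cite{Dru14, GK14a}. Graf and Kov\'acs proved it for all \emph{potentially Du~Bois}
varieties \cite[Cor.~1.5]{GK14b}, a class that includes the rational and the log
canonical ones. A recent preprint of OpenAI \cite{OAI26} constructs a normal surface
for which it fails.

Local freeness is only the first step in the hierarchy given by projective dimension.
For K\"ahler differentials, Vasconcelos conjectured that this hierarchy ends with
complete intersections \cite{Vas78}. The graded case is due to Avramov and Herzog
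\cite{AH94}, and the analogous statement for conormal modules is due to Briggs
\cite{Bri22}; see \cite{Her25} for the history. For the two other objects in
\eqref{eq:maps}, one is led to the following problem.

\begin{ques}\label{ques:main}
  For which varieties $X$ does $\Omega^{[1]}_X$ have finite projective dimension? For
  which ones are the Du~Bois complexes $\DB^p_X$ perfect?
\end{ques}

\noindent
Our main result answers the first question for all potentially Du~Bois varieties. It
answers the second one, for $p$ in any range $1 \le p \le m$, for all varieties.

\begin{thm}\label{thm:main}
  Let $X$ be a complex variety.
  \begin{enumerate}
  \item\label{itm:pdb} Assume that $X$ is potentially Du~Bois outside a closed subset
    of codimension at least three. Then $\Omega^{[1]}_X$ has finite projective
    dimension if and only if $X$ is a local complete intersection and smooth in
    codimension two. In that case $\Omega^{[1]}_X = \Omega^1_X$.
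  \item\label{itm:purity} In general, if $\Omega^{[1]}_X$ has finite projective
    dimension, then $X$ is normal, and the locus where $X$ is not a local complete
    intersection is the union of those components of $X_\sing$ that have codimension
    two in $X$.
  \item\label{itm:db} Let $m \ge 1$. The complexes $\DB^1_X, \dots, \DB^m_X$ are
    perfect if and only if $X$ is a local complete intersection with $m$-Du~Bois
    singularities.
  \end{enumerate}
\end{thm}

\noindent
This yields two homological characterizations of smoothness.

\begin{cor}[Smoothness criteria]\label{cor:smooth}
  A complex variety $X$ of dimension $n$ is smooth in each of the following cases.
  \begin{enumerate}
  \item\label{itm:half} The complex $\DB^p_X$ is perfect for
    $1 \le p \le \lceil n/2 \rceil$.
  \item\label{itm:both} The variety $X$ is potentially Du~Bois outside a closed subset
    of codimension at least three, and both $\sT_X$ and its dual have finite projective
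    dimension.
  \end{enumerate}
\end{cor}

Theorem~\ref{thm:main} assumes no grading, no Cohen--Macaulay property, and no bound on
the embedding codimension or on the length of the resolution. Part~(\ref{itm:purity})
shows that the failure of the Lipman--Zariski conjecture is the only obstacle to
part~(\ref{itm:pdb}): at the general point of each component mentioned there, $X$ is
singular and $\sT_X$ is free. The surface of \cite{OAI26} shows that this obstacle does
occur. That example is not used in any of our proofs.

Part~(\ref{itm:db}) bears on the theory of higher Du~Bois singularities. That theory was
developed for hypersurfaces \cite{MOPW23, JKSY22} and for local complete intersections
\cite{MP22}, with the condition on the equations imposed from the outset. We find that
both the condition on the equations and the Hodge-theoretic condition follow from a
single property of the complexes $\DB^p_X$. This property involves neither an embedding
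of $X$ nor a comparison with K\"ahler differentials.

\begin{rem}
  The complex $\DB^1_X$ cannot be omitted from (\ref{thm:main}.\ref{itm:db}). For
  $n \ge 3$, the quotient $X = \C^n/\{\pm1\}$ is not a local complete intersection,
  although $\DB^0_X = \sO_X$ and $\DB^2_X = \Omega^{[2]}_X$ are free, cf.~\cite{Gra15}.
  The range in (\ref{cor:smooth}.\ref{itm:half}) is optimal, because an ordinary double
  point of dimension $n$ is $(\lceil n/2 \rceil - 1)$-Du~Bois.
\end{rem}

\begin{rem}
  The Herzog--Vasconcelos conjecture predicts that $\sT_X$ is locally free whenever it
  has finite projective dimension. It would allow one to drop the assumption on the
  dual from (\ref{cor:smooth}.\ref{itm:both}). We do not prove that conjecture, even
  for Du~Bois varieties.
\end{rem}

\subsection{Outline of proofs}

A priori, neither map in \eqref{eq:maps} need be injective or surjective on cohomology.
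Our hypotheses thus give no information on a resolution of $\Omega^1_X$. What they
provide is a factorization: the pull-back of $1$-forms to a resolution of singularities
passes through a perfect complex. For $\DB^1_X$ this is functoriality, and for
$\Omega^{[1]}_X$ it comes from the extension theorems for differential forms. In
Theorem~\ref{thm:lci criterion} we show that any such factorization forces $X$ to be a
local complete intersection. The reason is that along a curve in $X$, the differentials
of high degree in the cotangent complex then satisfy a linear differential equation
without poles, so their ranks cannot drop at a singular point.

Part~(\ref{itm:db}) needs a second ingredient. By work of Musta\c t\u a and Popa, the
first failure of the higher Du~Bois property on a local complete intersection is
measured by a single coherent sheaf. We show that this sheaf would have finite
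projective dimension and, after a twist, a connection along $\sT_X$.
Theorem~\ref{thm:vanishing criterion} shows that these two properties are incompatible.

The first argument is inspired by the work of Avramov--Herzog \cite{AH94}, Briggs
\cite{Bri22} and Briggs--Iyengar \cite{BI23}, who study maps from the cotangent complex
to modules of finite projective dimension. It can be read as an explicit use of the
symmetry of the Atiyah class, cf.~\cite{Kap99}. The second argument is a singular
version of Bott's vanishing theorem \cite{Bot70}, and it is close in spirit to the
treatment of hypersurfaces by Scheja and Storch \cite{SS72}.

\subsection{Notation, definitions, and conventions}

A \emph{variety} is a reduced separated scheme of finite type over $\C$. It may be
reducible. We write
\[
  \sT_X = \sHom(\Omega^1_X, \sO_X), \qquad \Omega^{[1]}_X = \sHom(\sT_X, \sO_X).
\]
A complex is \emph{perfect} if it is locally quasi-isomorphic to a bounded complex of
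free modules of finite rank. A coherent sheaf has \emph{finite projective dimension} if
it is perfect. Factorizations of morphisms are understood in the derived category of
quasi-coherent sheaves.

\subsection{Du~Bois complexes and higher Du~Bois singularities}

Let $\varepsilon \colon X_\bullet \to X$ be a proper hypercovering by smooth varieties.
The $p$-th \emph{Du~Bois complex} of $X$ is
$\DB^p_X = R\varepsilon_* \Omega^p_{X_\bullet}$ \cite{DB81}. It is independent of
$\varepsilon$ and has bounded coherent cohomology, located in non-negative degrees.
There is a natural map $\Omega^p_X \to \DB^p_X$, which is an isomorphism over $X_\reg$.
For any resolution $\pi \colon Y \to X$, the pull-back of forms factors as
\begin{equation}\label{eq:DB functorial}
  \Omega^p_X \longrightarrow \DB^p_X \longrightarrow R\pi_* \Omega^p_Y .
\end{equation}

The variety $X$ is \emph{Du~Bois} if $\sO_X \to \DB^0_X$ is an isomorphism. It is
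\emph{potentially Du~Bois} if Zariski-locally it contains a nowhere dense reduced closed
subscheme $\Sigma$ such that $(X, \Sigma)$ is a Du~Bois pair \cite{GK14b}. All we need
to know about this notion is the result \cite[Cor.~1.5]{GK14b} quoted above. A local
complete intersection is \emph{$m$-Du~Bois} if $\Omega^p_X \to \DB^p_X$ is an
isomorphism for $0 \le p \le m$.

\section{Two homological criteria}\label{sec:criteria}

This section contains the two general results on which Theorem~\ref{thm:main} rests.
Neither of them involves Du~Bois singularities.

\begin{thm}[A complete intersection criterion]\label{thm:lci criterion}
  Let $X$ be a variety and $\pi \colon Y \to X$ a resolution of singularities. If the
  pull-back map $\Omega^1_X \to R\pi_* \Omega^1_Y$ factors through a perfect complex,
  then $X$ is a local complete intersection.
\end{thm}

The converse is clear, since $\Omega^1_X$ is perfect on a local complete intersection.
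The case where the perfect complex is $\Omega^1_X$ itself is Vasconcelos' conjecture for
varieties. For our applications it is essential to allow an arbitrary perfect complex,
possibly with cohomology in positive degrees.

\begin{dfn}\label{dfn:connection}
  A \emph{$\sT_X$-connection} on a coherent sheaf $\sM$ is a $\C$-linear map of sheaves
  $\nabla \colon \sM \to \sHom(\sT_X, \sM)$ such that
  $\nabla_\xi(gs) = g \nabla_\xi s + \xi(g) s$ for all local sections $\xi$ of $\sT_X$,
  $g$ of $\sO_X$ and $s$ of $\sM$. No integrability is required.
\end{dfn}

On a singular variety, such a connection does not force $\sM$ to be locally free. For
example, the residue field of an isolated singular point has one.

\begin{thm}[A vanishing criterion]\label{thm:vanishing criterion}
  Let $X$ be a variety that is a local complete intersection, and let $\sM$ be a
  coherent sheaf on $X$ with nowhere dense support. If $\sM$ has finite projective
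  dimension and admits a $\sT_X$-connection, then $\sM = 0$.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:lci criterion}}

We will use the theorem of Avramov and Halperin \cite{AH87}, see also \cite{Avr99}. It
says the following: if $L$ is the cotangent complex of $X$ over $\C$, and $x \in X$ is a
closed point with $H_i(L \Lotimes \C(x)) = 0$ for all $i \gg 0$, then $\sO_{X,x}$ is a
complete intersection. In this subsection all gradings are homological.

\subsubsection*{Step 1: Restriction to a curve}

Let $x \in X$ be a singular closed point. After shrinking $X$, we may assume that
$X = \Spec R$ and that the given perfect complex is a bounded complex $F$ of finite free
$R$-modules. Choose $y \in \pi^{-1}(x)$ and a smooth irreducible locally closed curve in
$Y$ that passes through $y$ and meets $\pi^{-1}(X_\reg)$. Let $V = \C[[t]]$ be its
completed local ring at $y$. The morphism $\Spec V \to X$ sends the closed point to $x$
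and the generic point into $X_\reg$. Restricting forms from $Y$ to the curve shows that
the pull-back map
\begin{equation}\label{eq:arc}
  \Omega^1_R \longrightarrow V\,dt \simeq V
\end{equation}
factors through $F$ in the derived category $D(R)$.

\subsubsection*{Step 2: A differential graded model}

Choose a quasi-isomorphism $(A, \partial) \to R$, where $A$ is the free
graded-commutative $\C$-algebra on finite sets $Z_i$ of variables of degree $i \ge 0$.
Let $A_+$ be the ideal of elements of positive degree. The dg module
$\Omega^1_A = \bigoplus_z A\,dz$ is semifree, and $L = \Omega^1_A \otimes_A R$ is the
cotangent complex of $R$ \cite{Qui70}.

For $a \in A$, denote by $\bar a$ its image under $A \to R \to V$, and put
$\tau(a) = d\bar a/dt$. Both $\bar a$ and $\tau(a)$ vanish if $a \in A_+$. The complex
$L_V = L \otimes_R V$ has the $V$-basis $\{dz : z \in Z_i\}$ in degree $i$. The map
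$d \colon A \to L_V$ commutes with $\partial$ and satisfies
$d(ab) = \bar a\, db + \bar b\, da$.

Restriction of scalars is an equivalence $D(R) \to D(A)$. Since $F$ is obtained from
finitely many shifts of $R$ by taking cones, it is isomorphic in $D(A)$ to a semifree dg
module $P$ with a \emph{finite} homogeneous basis $e_1, \dots, e_s$. Fix $N \ge 1$ with
$\deg e_j \le N$ for all $j$.

As $\Omega^1_A$ and $P$ are semifree, the factorization from Step~1 is represented by
morphisms of dg modules $\Omega^1_A \to P \to V$. Their composite is homotopic to the
map induced by \eqref{eq:arc}. It is in fact equal to that map, because $V$ is
concentrated in degree zero and $\Omega^1_A$ vanishes in negative degrees. We have thus
found a derivation $\delta \colon A \to P$ and an $A$-linear map
$\varphi \colon P \to V$, both of degree zero, such that
\[
  \partial \delta = \delta \partial, \qquad \varphi \partial = 0, \qquad
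  \varphi \delta = \tau .
\]

\subsubsection*{Step 3: An operator of order two}

Define a $\C$-linear map
\[
  \psi \colon P \to L_V, \qquad
  \psi \Big( \sum_j a_j e_j \Big) = \sum_j \varphi(e_j)\, da_j .
\]
It preserves degrees, since $\varphi(e_j) = 0$ unless $\deg e_j = 0$. The Leibniz rule
for $d$ gives
\begin{equation}\label{eq:psi}
  \psi(aw) = \bar a\, \psi(w) + \varphi(w)\, da \qquad (a \in A,\ w \in P).
\end{equation}
For homogeneous $a$, it follows from \eqref{eq:psi} and $\varphi\partial = 0$ that
\[
  \psi \partial (a e_j)
  = \varphi(e_j)\, d\partial a + (-1)^{\deg a} \psi(a\, \partial e_j)
  = \partial \psi(a e_j) + (-1)^{\deg a}\, \bar a\, \psi(\partial e_j).
\]
If $\deg(a e_j) > N$, then $a \in A_+$ and the last term is zero. Hence $\psi$ commutes
with $\partial$ on elements of degree greater than $N$. This is where the finiteness of
the basis of $P$ is used.

Set $D = \psi \delta \colon A \to L_V$. By what we have just seen,
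\begin{equation}\label{eq:commute}
  \partial D(a) = D(\partial a) \qquad \text{if } \deg a > N .
\end{equation}
Applying \eqref{eq:psi} to $\delta(ab) = a\,\delta b + (-1)^{\deg a \deg b}\, b\,\delta a$,
we also obtain
\begin{equation}\label{eq:product}
  D(A_+^2) = 0, \qquad
  D(cb) = \bar c\, D(b) + \tau(c)\, db \quad (c \in A_0,\ b \in A_+).
\end{equation}

\subsubsection*{Step 4: A differential equation}

Fix $i \ge N$. For $z \in Z_{i+1}$, write
\[
  \partial z = \sum_{w \in Z_i} c_{zw}\, w + q_z, \qquad c_{zw} \in A_0,\ q_z \in A_+^2 .
\]
Then $\partial(dz) = \sum_w \bar c_{zw}\, dw$, so $C(t) = (\bar c_{zw})$ is the matrix of
$\partial \colon (L_V)_{i+1} \to (L_V)_i$. For each $k$, let $B_k$ be the square matrix
over $V$ defined by $D(z) = \sum_{z' \in Z_k} (B_k)_{zz'}\, dz'$ for $z \in Z_k$. By
\eqref{eq:commute} and \eqref{eq:product},
\[
  \partial D(z) = \sum_w \bar c_{zw}\, D(w) + \sum_w \tau(c_{zw})\, dw
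  \qquad (z \in Z_{i+1}).
\]
In matrix form, this says that
\begin{equation}\label{eq:ode}
  \frac{dC}{dt} = B_{i+1} C - C B_i .
\end{equation}
The entries of $B_k$ lie in $\C[[t]]$. Hence there is an invertible matrix $G_k$ over
$\C[[t]]$ with $dG_k/dt = B_k G_k$ and $G_k(0) = 1$. By \eqref{eq:ode}, the matrix
$G_{i+1}^{-1} C G_i$ has derivative zero, so it is equal to $C(0)$. In particular,
$C(0)$ has the same rank as $C(t)$.

It follows that for all $i > N$,
\[
  \dim_\C H_i \big( L \otimes_R \C(x) \big)
  = \dim_{\C((t))} H_i \big( L \otimes_R \C((t)) \big).
\]
The right-hand side is zero, since $\Spec \C((t))$ maps to the smooth locus of $X$. By
the theorem of Avramov and Halperin, $\sO_{X,x}$ is a complete intersection. \qed

\subsection{Proof of Theorem~\ref{thm:vanishing criterion}}

Suppose that $\sM \ne 0$. We will compute a Chern number of $\sM$ in two ways and obtain
different answers.

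\subsubsection*{Step 1: Reduction to finite length}

We may assume that $X$ is affine and of pure dimension. Let $d < \dim X$ be the
dimension of $\supp \sM$. By Noether normalization, there is a morphism $X \to \A^d$
whose restriction to $\supp \sM$ is finite and surjective. Let $K$ be an algebraic
closure of the function field of $\A^d$, and let $X_K$ be the geometric generic fibre.
It is a reduced local complete intersection over $K$, of pure dimension $\dim X - d$.

The pull-back $\sM_K$ is nonzero and has finite length. It has finite projective
dimension because $X_K \to X$ is flat. If a vector field $\xi$ is tangent to the fibres
of $X \to \A^d$, then $\nabla_\xi$ is linear over the coordinate ring of $\A^d$. Since
$\sT_{X_K/K}$ is the pull-back of $\sT_{X/\A^d}$, the sheaf $\sM_K$ inherits a
$\sT_{X_K/K}$-connection.

The field $K$ is abstractly isomorphic to $\C$. After replacing $X$ by an open subset of
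$X_K$, we may therefore assume that $\sM$ is supported at a single point $x$, and that
$X$ is a complete intersection of dimension $n \ge 1$ in an affine open subset of an
affine space. In particular, we can fix a trivialization $\omega_X \simeq \sO_X$.

Let $\ol X$ be a projective variety containing $X$ as a dense open subset, and let
$\pi \colon Y \to \ol X$ be a projective resolution. We regard $\sM$ as a sheaf on
$\ol X$ and choose a finite locally free resolution $E_\bullet \to \sM$.

\subsubsection*{Step 2: Riemann--Roch}

The virtual tangent bundle of $X$ is trivial, so the homological Todd class of $X$ is
$[X]$ \cite[Cor.~18.3.1]{Ful98}. The local Riemann--Roch formula
\cite[Ex.~18.3.12]{Ful98} then says that the length of $\sM$ is the degree of
$\ch^X_x(E_\bullet) \cap [X]$, where $\ch^X_x$ is the localized Chern character. This
class is unchanged if $X$ is replaced by $\ol X$. By the projection formula,
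\begin{equation}\label{eq:RR}
  \int_Y \ch_n(\pi^* E_\bullet) = \int_{\ol X} \ch(E_\bullet) \cap [\ol X]
  = \length \sM > 0 .
\end{equation}

\subsubsection*{Step 3: The Atiyah class}

The sequences of first-order principal parts of the bundles $E_j$ define the Atiyah
class $\at \colon \sM \to \sM \Lotimes \Omega^1_{\ol X}[1]$ and its powers
\[
  \at^k \colon \sM \to \sM \Lotimes \Omega^k_{\ol X}[k].
\]
The trace $\tr(\at^n) \in H^n(\ol X, \Omega^n_{\ol X})$ pulls back to a fixed nonzero
multiple of $\ch_n(\pi^* E_\bullet) \in H^n(Y, \omega_Y)$ \cite[Ch.~V]{Ill71}. Let
$\omega_{\ol X}$ be the dualizing sheaf, and consider the composite
\[
  c \colon \Omega^n_{\ol X} \to \pi_* \omega_Y \to \omega_{\ol X} .
\]
The second arrow comes from duality for $\pi$, and it is compatible with the trace maps
$H^n(Y, \omega_Y) \to \C$ and $H^n(\ol X, \omega_{\ol X}) \to \C$. Hence \eqref{eq:RR}
implies that
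\begin{equation}\label{eq:nonzero}
  (1 \otimes c) \circ \at^n \colon \sM \to \sM \Lotimes \omega_{\ol X}[n]
  \quad \text{is nonzero.}
\end{equation}

All complexes occurring from now on are supported at $x$, so we may work on $X$, where
$\omega_X \simeq \sO_X$. The map in \eqref{eq:nonzero} is $\at^{n-1}$ followed by a
shift of
\[
  \sM \Lotimes \Omega^{n-1}_X \xrightarrow{\ \at \otimes 1\ }
  \sM \Lotimes \Omega^1_X \Lotimes \Omega^{n-1}_X [1]
  \xrightarrow{\ 1 \otimes (c \circ \wedge)\ } \sM[1].
\]
By adjunction, the latter composite corresponds to a map
\begin{equation}\label{eq:adjoint}
  \sM \xrightarrow{\ \at\ } \sM \Lotimes \Omega^1_X[1]
  \xrightarrow{\ \beta[1]\ } R\sHom(\Omega^{n-1}_X, \sM)[1].
\end{equation}
The source of $\beta$ has cohomology in degrees $\le 0$, and its target has cohomology
in degrees $\ge 0$. So $\beta$ factors through the sheaf map
$\sM \otimes \Omega^1_X \to \sHom(\Omega^{n-1}_X, \sM)$. The pairing $c \circ \wedge$
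defines a homomorphism $\Omega^{n-1}_X \to \sT_X$, so this sheaf map factors in turn
through the contraction
\[
  \kappa \colon \sM \otimes \Omega^1_X \to \sHom(\sT_X, \sM).
\]
The induced map $\sM \to \sHom(\sT_X, \sM)[1]$ is the class of the push-out along
$\kappa$ of the sequence of principal parts
\[
  0 \to \sM \otimes \Omega^1_X \to \mathscr P^1(\sM) \to \sM \to 0 .
\]
A splitting of this push-out is the same thing as a $\sT_X$-connection on $\sM$. Thus
\eqref{eq:adjoint} is zero, which contradicts \eqref{eq:nonzero}. \qed

\section{Proof of Theorems~(\ref{thm:main}.\ref{itm:pdb}) and
  (\ref{thm:main}.\ref{itm:purity})}

\begin{lem}\label{lem:normal}
  If $\Omega^{[1]}_X$ has finite projective dimension, then $X$ is normal, and $\sT_X$
  is free at every point of codimension at most two.
\end{lem}

\begin{proof}
  Let $\eta \in X$ be a point, not necessarily closed, whose local ring has depth
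  $s \le 2$. Being a dual, $\Omega^{[1]}_{X,\eta}$ has depth at least $s$. It is
  therefore free, by the Auslander--Buchsbaum formula. The module $\sT_{X,\eta}$ is a
  direct summand of its own double dual, so it is free as well. By Lipman's theorem
  \cite[Thm.~3]{Lip65}, freeness of $\sT_{X,\eta}$ implies that $\sO_{X,\eta}$ is
  normal. In particular, every local ring of $X$ of depth at most one is regular, and
  Serre's criterion shows that $X$ is normal.
\end{proof}

\begin{prp}\label{prp:R2}
  Let $X$ be a normal variety that is smooth in codimension two. Then $\Omega^{[1]}_X$
  has finite projective dimension if and only if $X$ is a local complete intersection.
  In that case $\Omega^1_X$ is reflexive.
\end{prp}

\begin{proof}
  Let $\pi \colon Y \to X$ be a resolution. Flenner's extension theorem \cite{Fle88}
  says that $\pi_* \Omega^p_Y$ is reflexive whenever $X_\sing$ has codimension at least
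  $p + 2$. Hence the pull-back of $1$-forms factors as
  \[
    \Omega^1_X \longrightarrow \Omega^{[1]}_X = \pi_* \Omega^1_Y \longrightarrow
    R\pi_* \Omega^1_Y .
  \]
  If $\Omega^{[1]}_X$ has finite projective dimension, then $X$ is a local complete
  intersection by Theorem~\ref{thm:lci criterion}.

  Conversely, if $X$ is a local complete intersection, the conormal sequence shows that
  $\Omega^1_X$ has projective dimension at most one. At a singular point, $\sO_X$ has
  depth at least three, so $\Omega^1_X$ has depth at least two. It follows that
  $\Omega^1_X$ is reflexive, and hence equal to $\Omega^{[1]}_X$.
\end{proof}

\begin{proof}[Proof of Theorem~(\ref{thm:main}.\ref{itm:purity})]
  The variety $X$ is normal by Lemma~\ref{lem:normal}. Let $W$ be the union of the
  components of $X_\sing$ of codimension two. By Proposition~\ref{prp:R2},
  $X \setminus W$ is a local complete intersection. If $\eta$ is a generic point of $W$,
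  then $\sT_{X,\eta}$ is free by Lemma~\ref{lem:normal}, while $\sO_{X,\eta}$ is not
  regular. The Lipman--Zariski conjecture holds for local complete intersections, by
  \cite{Kal11} or by Lemma~\ref{lem:tangent lci} below. So $\sO_{X,\eta}$ is not a
  complete intersection. As the complete intersection locus is open, it is disjoint
  from $W$.
\end{proof}

\begin{proof}[Proof of Theorem~(\ref{thm:main}.\ref{itm:pdb})]
  Suppose that $\Omega^{[1]}_X$ has finite projective dimension. By
  Lemma~\ref{lem:normal}, $X$ is normal, and there is an open subset $U \subset X$ with
  complement of codimension at least three such that $U$ is potentially Du~Bois and
  $\sT_U$ is locally free. By \cite[Cor.~1.5]{GK14b}, $U$ is smooth, and
  Proposition~\ref{prp:R2} applies. Conversely, a local complete intersection that is
  smooth in codimension two is normal, so Proposition~\ref{prp:R2} applies again.
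\end{proof}

\section{Preparation for the proof of Theorem~(\ref{thm:main}.\ref{itm:db})}

\subsection{A trace argument}

The following lemma will start an induction on $m$.

\begin{lem}\label{lem:trace}
  If $\DB^1_X$ is perfect, then $X$ is Du~Bois.
\end{lem}

\begin{proof}
  We may assume that $X$ is connected and not a point. The cup product for
  $R\varepsilon_*$ gives a map $\DB^0_X \Lotimes \DB^1_X \to \DB^1_X$ that extends the
  action of $\sO_X$. Since $\DB^1_X$ is perfect, we obtain maps
  \[
    \sO_X \longrightarrow \DB^0_X \longrightarrow R\sHom(\DB^1_X, \DB^1_X)
    \xrightarrow{\ \tr\ } \sO_X .
  \]
  Their composite is multiplication by the rank of $\DB^1_X$. This rank is constant, and
  it is nonzero because at a smooth point it equals the dimension of $X$. So
  $\sO_X \to \DB^0_X$ has a left inverse. By Kov\'acs' criterion \cite[Thm.~2.3]{Kov99},
  this implies that $X$ is Du~Bois.
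\end{proof}

\subsection{Two filtrations on local cohomology}

We recall the results of Musta\c t\u a and Popa that we need, written in terms of right
$\mathscr D$-modules.

\begin{ntn}\label{ntn:loc coh}
  Let $\iota \colon X \hookrightarrow M$ be a closed embedding of a variety into a
  smooth irreducible variety, with ideal sheaf $\sI$. Assume that $X$ is a local
  complete intersection of pure codimension $r \ge 1$. The local cohomology sheaf
  $\sN = \mathscr H^r_X(\omega_M)$ is a right $\mathscr D_M$-module underlying a mixed
  Hodge module \cite{Sai90}. Let $F_\bullet$ be its Hodge filtration, indexed so that
  $F_0$ is the first nonzero piece. Let
  \[
    E_k = \{ s \in \sN \mid \sI^{k+1} s = 0 \}
  \]
  be the filtration by order of the pole, with $E_{-1} = 0$. Both filtrations consist of
  coherent $\sO_M$-modules, and vector fields raise their indices by at most one. We
  have $E_0 \simeq \omega_X$. More generally,
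  $\gr^E_k \simeq \sHom(\sI^k/\sI^{k+1}, \omega_X)$ is a locally free $\sO_X$-module.

  For $p \ge 0$, consider the graded piece of the de~Rham complex of $\sN$,
  \[
    G^F_p = \Big[ \gr^F_0 \otimes \textstyle\bigwedge^p \sT_M \to
    \gr^F_1 \otimes \bigwedge^{p-1} \sT_M \to \dots \to \gr^F_p \Big],
  \]
  placed in degrees $0, \dots, p$. Its differentials are $\sO_M$-linear. Define $G^E_p$
  in the same way. Finally, put $\mathbb D = R\sHom_{\sO_M}(-, \omega_M)[r]$, so that
  $\mathbb D \circ \iota_* \simeq \iota_* \circ R\sHom_{\sO_X}(-, \omega_X)$.
\end{ntn}

\begin{thm}[{\cite[Thm.~F, \S3, \S5]{MP22}}]\label{thm:MP}
  In the situation of Notation~\ref{ntn:loc coh}, the following hold.
  \begin{enumerate}
  \item\label{itm:MP1} We have $F_k \subset E_k$ for all $k$. The variety $X$ is
    $m$-Du~Bois if and only if $F_k = E_k$ for all $k \le m$.
  \item\label{itm:MP2} There is an isomorphism
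    $\iota_* \DB^p_X \simeq \mathbb D(G^F_p)$ in the derived category of $M$.
  \item\label{itm:MP3} If $X$ is $m$-Du~Bois, then $X_\sing$ has codimension at least
    $2m + 1$ in $X$. \qed
  \end{enumerate}
\end{thm}

\subsection{The defect sheaf}

In this subsection we fix $p \ge 1$ and assume that $X$ is $(p-1)$-Du~Bois, so that
$F_k = E_k$ for $k < p$. Set
\[
  \sQ = E_p / F_p .
\]
This is a coherent $\sO_X$-module, because $\sI E_p \subset E_{p-1} \subset F_p$. By
(\ref{thm:MP}.\ref{itm:MP1}), its support is the locus where $X$ is not $p$-Du~Bois. In
particular, the support is contained in $X_\sing$.

\begin{lem}\label{lem:Q perfect}
  The complex $\DB^p_X$ is perfect if and only if $\sQ$ has finite projective dimension
  over $\sO_X$.
\end{lem}

\begin{proof}
  The inclusion $F_\bullet \subset E_\bullet$ induces an exact sequence of complexes
  \[
    0 \to G^F_p \to G^E_p \to \sQ[-p] \to 0 .
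  \]
  Put $K = \sHom_{\sO_X}(G^E_p, \omega_X)$. This is a complex of locally free
  $\sO_X$-modules in degrees $-p, \dots, 0$, and $\iota_* K \simeq \mathbb D(G^E_p)$. By
  (\ref{thm:MP}.\ref{itm:MP2}), applying $\mathbb D$ gives a distinguished triangle
  on~$M$,
  \[
    \mathbb D(\sQ[-p]) \longrightarrow \iota_* K \xrightarrow{\ \beta\ }
    \iota_* \DB^p_X \xrightarrow{\ +1\ } .
  \]
  Perfection over $\sO_X$ cannot be tested on $M$, so we have to lift $\beta$ to $X$.
  The complex $K$ lies in degrees $\le 0$, and $\DB^p_X$ lies in degrees $\ge 0$. On $X$
  as well as on $M$, a morphism between them is therefore the same as a homomorphism
  between their zeroth cohomology sheaves. Hence $\beta = \iota_* \alpha$ for a morphism
  $\alpha \colon K \to \DB^p_X$ in the derived category of $X$.

  Let $C$ be a cone of $\alpha$, and let $C' = R\sHom_{\sO_X}(C, \omega_X)$. By the
  triangle above, $\iota_* C' \simeq \sQ[-p-1]$. Thus $C'$ has at most one nonzero
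  cohomology sheaf, and $C' \simeq \sQ[-p-1]$ on $X$. Since $K$ is perfect, $\DB^p_X$ is
  perfect if and only if $C$ is. Since $X$ is Gorenstein, $C$ is perfect if and only if
  $C'$ is.
\end{proof}

\begin{lem}\label{lem:Q connection}
  The sheaf $\sHom(\omega_X, \sQ)$ admits a $\sT_X$-connection.
\end{lem}

\begin{proof}
  A vector field $\xi$ on $M$ acts on $\sN$ by the Lie derivative
  $\Lie_\xi s = -s \cdot \xi$. For a function $g$, we have
  \begin{equation}\label{eq:Lie}
    \Lie_{g\xi} s = \Lie_\xi(gs) = g \Lie_\xi s + \xi(g) s .
  \end{equation}
  Let $\sT' \subset \sT_M$ be the sheaf of vector fields $\xi$ with
  $\xi(\sI) \subset \sI$, so that $\sT_X = \sT'/\sI\sT_M$. Let $\xi$ be a local section
  of $\sT'$. By \eqref{eq:Lie}, $\Lie_\xi$ preserves each $E_k$.

  It also preserves each $F_k$. Indeed, the mixed Hodge module structure on local
  cohomology is defined in the analytic category too, compatibly with analytification
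  \cite{Sai90}. So $F_k^\an \subset E_k^\an$ is invariant under every biholomorphism
  between open subsets of $M^\an$ that respects $X$. This applies to the local flow
  $\Phi_u$ of $\xi$. If $s$ is a local section of $F_k^\an$, then so is $\Phi_u^* s$ for
  all small $u$. The sections of a coherent analytic subsheaf form a closed subspace, so
  the derivative $\Lie_\xi s$ at $u = 0$ lies in $F_k^\an$ as well.

  Thus $\sT'$ acts on $\sQ$ and on $E_0 \simeq \omega_X$. We claim that $\sI\sT_M$ acts
  by zero on both. Let $g \in \sI$ and $\eta \in \sT_M$. If $s \in E_0$, then
  $\Lie_{g\eta} s = \Lie_\eta(gs) = 0$. If $s \in E_p$, then
  $gs \in E_{p-1} = F_{p-1}$, and so $\Lie_{g\eta} s = \Lie_\eta(gs) \in F_p$. This
  proves the claim, and both actions descend to $\sT_X$.

  For local sections $\xi$ of $\sT_X$ and $h$ of $\sHom(\omega_X, \sQ)$, set
  \[
    \nabla_\xi h = \Lie_\xi \circ\, h - h \circ \Lie_\xi .
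  \]
  The second equality in \eqref{eq:Lie} shows that $\nabla_\xi h$ is $\sO_X$-linear and
  that $\nabla_\xi$ satisfies the Leibniz rule. The first equality gives
  $(\nabla_{g\xi} h)(s) = (\nabla_\xi h)(gs) = g (\nabla_\xi h)(s)$. So $\nabla$ is a
  $\sT_X$-connection.
\end{proof}

\section{Proof of Theorem~(\ref{thm:main}.\ref{itm:db})}

The statement is local, so we may assume that $X$ is affine and connected.

Suppose that $\DB^1_X, \dots, \DB^m_X$ are perfect. By \eqref{eq:DB functorial} with
$p = 1$ and Theorem~\ref{thm:lci criterion}, $X$ is a local complete intersection.
Choose an embedding as in Notation~\ref{ntn:loc coh}. We prove by induction that $X$ is
$p$-Du~Bois for $0 \le p \le m$. The case $p = 0$ is Lemma~\ref{lem:trace}.

Let $1 \le p \le m$, and assume that $X$ is $(p-1)$-Du~Bois. Consider the defect sheaf
$\sQ = E_p/F_p$, and put $\sM = \sHom(\omega_X, \sQ)$. As $\omega_X$ is invertible,
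$\sM$ is locally isomorphic to $\sQ$. It is supported in $X_\sing$, it has finite
projective dimension by Lemma~\ref{lem:Q perfect}, and it has a $\sT_X$-connection by
Lemma~\ref{lem:Q connection}. Theorem~\ref{thm:vanishing criterion} shows that
$\sM = 0$. Hence $F_p = E_p$, and $X$ is $p$-Du~Bois.

Conversely, let $X$ be a local complete intersection with $m$-Du~Bois singularities.
For $1 \le p \le m$, the sheaf $E_p/F_p$ is zero by (\ref{thm:MP}.\ref{itm:MP1}), so
$\DB^p_X$ is perfect by Lemma~\ref{lem:Q perfect}. \qed

\section{Proof of Corollary~\ref{cor:smooth}}

For (\ref{cor:smooth}.\ref{itm:half}), we may assume that $n \ge 1$. Put
$m = \lceil n/2 \rceil$. By Theorem~(\ref{thm:main}.\ref{itm:db}), $X$ is a local
complete intersection with $m$-Du~Bois singularities. By (\ref{thm:MP}.\ref{itm:MP3}),
its singular locus has codimension at least $2m + 1 > n$, so it is empty.

In the situation of (\ref{cor:smooth}.\ref{itm:both}), the dual of $\sT_X$ is
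$\Omega^{[1]}_X$. So $X$ is a local complete intersection by
Theorem~(\ref{thm:main}.\ref{itm:pdb}), and the following consequence of
Theorem~\ref{thm:vanishing criterion} completes the proof.

\begin{lem}\label{lem:tangent lci}
  Let $X$ be a variety that is a local complete intersection. If $\sT_X$ has finite
  projective dimension, then $X$ is smooth.
\end{lem}

\begin{proof}
  Embed $X$ locally into a smooth variety $M$, with ideal sheaf $\sI$, and consider the
  exact sequence
  \[
    0 \to \sT_X \to \sT_M|_X \to \sHom(\sI/\sI^2, \sO_X) \to \sT^1_X \to 0 .
  \]
  The two middle terms are locally free. So $\sT^1_X$ has finite projective dimension,
  and its support is $X_\sing$ by the Jacobian criterion.

  For a vector field $\xi$ on $M$ with $\xi(\sI) \subset \sI$ and a homomorphism
  $h \colon \sI/\sI^2 \to \sO_X$, define a new homomorphism by
  \[
    (\nabla_\xi h)(f) = \xi(h(f)) - h(\xi f) \qquad (f \in \sI).
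  \]
  This expression is $\sO_M$-linear in $\xi$ and satisfies the Leibniz rule in $h$. If
  $h$ comes from a vector field $\eta$ on $M$, then $\nabla_\xi h$ comes from
  $[\xi, \eta]$. If $\xi = g\eta$ with $g \in \sI$, then $\nabla_\xi h$ comes from
  $-h(g)\eta$. Hence $\nabla$ induces a $\sT_X$-connection on $\sT^1_X$.
  Theorem~\ref{thm:vanishing criterion} shows that $\sT^1_X = 0$, so $X$ is smooth.
\end{proof}

\end{document}
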